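\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{enumitem}
\setlist{leftmargin=*}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\di}{\mathrm{d}}
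\newcommand{\WZ}{S_{\mathrm{WZ}}}
\newcommand{\FKM}{\mathrm{FKM}}
\newcommand{\EBZ}{\mathrm{EBZ}}
\newcommand{\scal}[2]{\left\langle #1,#2\right\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Optimal regularity of harmonic maps into Lie groups]{Optimal regularity of harmonic maps into compact Lie groups: \\ From the Wess--Zumino action to Wannier functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that energy minimizing maps and stable stationary harmonic maps into any compact Lie group with a bi-invariant metric are smooth in dimension three. In higher dimension their singular set has codimension at least four, which is optimal. This settles the cases $Sp(\ell)$ with $\ell\ge 8$, $G_2$, $F_4$ and $E_8$, which earlier work left open. One argument covers all groups: the gradient of the Wess--Zumino action destabilizes every harmonic $2$-sphere, and gives the sharp bound $-2$ for the lowest eigenvalue of the Jacobi operator.

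We then determine the decay of maximally localized Wannier functions of $3$-dimensional insulators under the constraint of fermionic time-reversal symmetry. The optimal Bloch frame is analytic away from the eight invariant momenta, and the Wannier functions are $O(|x|^{-3})$. The exponent is sharp in every non-trivial $\Z_2$ phase. For one Kramers pair we classify the singularities, and show that the strong Fu--Kane--Mele index is the parity of their number.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A common way to fix a gauge is to make the connection as small as possible in $L^2$. In Yang--Mills theory this produces the global Coulomb gauge \cite{DZ}, and in band theory it produces the maximally localized Wannier functions of Marzari and Vanderbilt \cite{MV}. Up to terms of lower order, the quantity being minimized is the Dirichlet energy of a map into a compact Lie group $G$. Minimizers exist in the Sobolev space $H^1$, and one would like to know whether they are smooth.

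For a general compact target, Schoen and Uhlenbeck \cite{SU82} showed that the singular set of a minimizer has codimension at least three. Singularities of exactly this codimension are modelled on cones $x\mapsto g(x/|x|)$ in $\R^3$, where $g$ is a harmonic $2$-sphere. Since $\pi_2(G)=0$, topology does not force such cones when the target is a Lie group, but neither does it forbid them. Harmonic spheres in these targets have long been known to be unstable \cite{BRS,Valli,Uhlenbeck}. This is not enough: by Hardy's inequality, the cone over $g$ is unstable only if the lowest eigenvalue of the Jacobi operator of $g$ lies below $-1/4$.

The required estimate has been obtained for one class of groups at a time. The case $G=SU(2)$ is contained in the work of Schoen and Uhlenbeck on maps into spheres \cite{SU84}. Panati and Pisante \cite{PP} treated $U(m)$ for $m\le3$, and deduced the exponential decay of maximally localized Wannier functions for up to three bands in dimension three. Recently Krantz \cite{Krantz} proved that stable stationary harmonic maps into a compact simple group have a singular set of codimension at least four, provided the group is not
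\begin{equation}\label{eq:list}
Sp(\ell)\ \ (\ell\ge8),\qquad G_2,\qquad F_4,\qquad E_8 .
\end{equation}
To our knowledge, the groups in \eqref{eq:list} have remained open.

Our first purpose is to prove the codimension four bound for every compact Lie group (Theorem~\ref{thm:regularity}). The proof has a parallel in the method by which Monaco and Tauber \cite{MT} compute Wess--Zumino amplitudes. They join the field $U_P=\Id-2P$ to the identity through $\eu^{\iu\pi tP}$. They also differentiate the Wess--Zumino action and the Polyakov--Wiegmann functional along deformations, so that Stokes' theorem leaves only integrals over the surface. When $P$ is the Bott projector on $S^2$, the field $U_P$ is harmonic, and this same deformation lowers its energy. A general harmonic sphere $g$ is not of the form $U_P$, but the direction of the deformation still makes sense: it is the $H^1$-gradient $X$ of the Wess--Zumino action at $g$. In this direction the Polyakov--Wiegmann cross term in the energy is itself a Wess--Zumino variation, and can be evaluated exactly. We obtain
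\begin{equation}\label{eq:intro}
H_g(X)=-E[g]\le-2\int_{S^2}|X|^2
\end{equation}
for the Hessian $H_g$ of the energy $E$ (Theorem~\ref{thm:main}). No structure theory of $G$ is involved.

The field $X$ is a classical object. It is the potential of the conserved current of $g$, it is tangent to Uhlenbeck's extended solution \cite{Uhlenbeck}, and for $G=SU(2)$ it parametrizes the surface of constant mean curvature associated with $g$ \cite{Bobenko}. What we add is its use as a test field, for which the Poincar\'e inequality supplies the quantitative bound in \eqref{eq:intro}.

Our second purpose is to treat the time-reversal symmetric version of the Wannier problem. Without symmetry, a periodic insulator in dimension at most three has Wannier functions of finite spread exactly when its Chern numbers vanish, and it then has exponentially localized ones \cite{Panati,MPPT}; see \cite{Bols} for recent results without periodicity. If the Wannier functions must come in Kramers pairs, the Fu--Kane--Mele invariants \cite{FuKane,FKM} obstruct exponential localization \cite{FMP}. Power-law tails in topological bands have been discussed in the physics literature \cite{LDLK}, but we know of no regularity theorem for the constrained minimizers. We show in Theorem~\ref{thm:TRS} that in dimension three they always exist and decay at least like $|x|^{-3}$, the best rate that a non-trivial invariant allows. For a single Kramers pair, an equivariant version of \eqref{eq:intro} identifies their singularities completely.

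Section~\ref{sec:definitions} fixes the notation and states the results. Section~\ref{sec:gradient} contains the proof of \eqref{eq:intro} and its equivariant counterpart. The regularity theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusions} lists what remains open. The facts we quote from the regularity theory of harmonic maps are stated in the Appendix.

\section{Definitions and main results}\label{sec:definitions}

Throughout, $G$ is a compact connected Lie group, written as a matrix group. It carries a bi-invariant metric, given by an $\Ad$-invariant inner product $\scal{\cdot}{\cdot}$ on its Lie algebra $\g$. Invariance means that
\[
\chi(A,B,C):=\scal{A}{[B,C]}
\]
is totally antisymmetric. For $G=U(m)$ we take $\scal AB=-\Tr(AB)$. The symbol $\|\cdot\|$ denotes the $L^2$ norm when applied to $\g$-valued functions.

\subsection{Energy, stability, Wess--Zumino action}

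Let $M$ be a Riemannian manifold of dimension $n$. For $u\colon M\to G$ we write $\alpha=u^{-1}\di u$.

\begin{definition}[Energy and Hessian]
The \emph{energy} of $u$ is $E[u]:=\int_M|\alpha|^2$. The map is \emph{harmonic} if it is a critical point of $E$. Its \emph{Hessian}, evaluated on a compactly supported $Z\colon M\to\g$, is
\[
H_u(Z):=\frac12\,\frac{\di^2}{\di t^2}\Big|_{t=0}E[u\,\eu^{tZ}].
\]
This is the quadratic form of the Jacobi operator of $u$.
\end{definition}

The applications require terms of lower order. We therefore also consider
\begin{equation}\label{eq:Etilde}
\widetilde E[u]:=E[u]+\int_M\big(b(x,u)\cdot\di u+c(x,u)\big),
\end{equation}
where $b$ and $c$ are smooth.

\begin{definition}[Minimizing and stable stationary maps]
Let $u\in H^1_{\mathrm{loc}}(M;G)$.
\begin{enumerate}
\item It is \emph{locally minimizing} for $\widetilde E$ if every point has a neighbourhood in which no compactly supported modification of $u$ lowers $\widetilde E$.
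\item It is \emph{stationary} if it is weakly harmonic and also critical for $E$ under compactly supported deformations of the domain. It is \emph{stable} if moreover its second variation is non-negative.
\end{enumerate}
The \emph{singular set} of $u$ is the complement of the largest open set on which $u$ is smooth.
\end{definition}

\begin{definition}[Wess--Zumino action \cite{Witten}]
A smooth field $g\colon S^2\to G$ extends to a map $\widetilde g$ on the $3$-ball, because $\pi_2(G)=0$. We regard $\chi$ as a bi-invariant closed $3$-form on $G$, and set $\WZ[g]:=\int\widetilde g^*\chi$.
\end{definition}

For $G=U(m)$ this is $-4\pi$ times the action used in \cite{MT}. A change of extension shifts $\WZ$ by a constant, so its derivative is unambiguous.

\subsection{Bloch frames and Wannier functions}

Let $\Lambda\subset\R^3$ be a lattice, $\Lambda^*$ its dual, and $\T^3=\R^3/\Lambda^*$ the Brillouin torus with normalized measure $\di\bk$. Let $P(\bk)$, $\bk\in\T^3$, be a real-analytic family of orthogonal projectors of rank $m$ on a Hilbert space $\Hi$. Let $y_1,y_2,y_3$ be bounded self-adjoint operators on $\Hi$, describing the position inside the unit cell. This covers tight-binding models, as well as gapped groups of bands of periodic Schr\"odinger operators, for which $\Hi$ is the $L^2$ space of the cell \cite{PP}.

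\begin{definition}[Spread \cite{MV}]
A \emph{Bloch frame} is a map $e=(e_1,\dots,e_m)$ in $H^1(\T^3;\Hi^m)$ whose value is an orthonormal basis of $\Ran P(\bk)$ for almost every $\bk$. Its \emph{Wannier functions} and its \emph{spread} are
\[
w_a(\gamma):=\int\eu^{\iu\bk\cdot\gamma}e_a(\bk)\,\di\bk\quad(\gamma\in\Lambda),\qquad
\Omega[e]:=\sum_{a=1}^m\ \min_{r_a\in\R^3}\ \sum_{j=1}^3\int\big\|(\iu\partial_j+y_j-r_{a,j})e_a\big\|^2\di\bk .
\]
The optimal $r_a$ are the \emph{centres} of the Wannier functions.
\end{definition}

We call the family \emph{time-reversal symmetric} if there is an antiunitary operator $\theta$ with
\[
\theta^2=-\Id,\qquad \theta P(\bk)\theta^{-1}=P(-\bk),\qquad \theta y_j=y_j\theta .
\]
Then $m$ is even. Let $J$ be the $m\times m$ block diagonal matrix with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. A frame, viewed as a row of vectors, is \emph{symmetric} if $e(-\bk)=(\theta e(\bk))J$. Two symmetric frames are related by $e=fU$, where
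\begin{equation}\label{eq:equivariant}
U(-\bk)=\Theta\,U(\bk),\qquad\Theta\,U:=J^{-1}\,\overline U\,J .
\end{equation}
Maps satisfying \eqref{eq:equivariant}, with values in $U(m)$ or in its Lie algebra, are called \emph{equivariant}. The matrices fixed by $\Theta$ form the group $Sp(m/2)$ and have determinant $1$.

Let $\mathcal K\subset\T^3$ be the set of the eight points with $\bk=-\bk$. At $\bk_*\in\mathcal K$ choose a basis $e_*$ of $\Ran P(\bk_*)$ that is orthonormal and satisfies $e_*=(\theta e_*)J$. Then
\begin{equation}\label{eq:localframe}
f(\bk):=P(\bk)e_*\,\big(e_*^*P(\bk)e_*\big)^{-1/2}
\end{equation}
is an analytic symmetric frame near $\bk_*$. When working near $\bk_*$ we take it as the origin.

\begin{definition}[Charge]
Let $e=fU$ be a symmetric frame that is continuous on a punctured ball around $\bk_*\in\mathcal K$. The punctured ball is simply connected, so $\det U=\eu^{\iu\vartheta}$ with $\vartheta$ continuous. By \eqref{eq:equivariant},
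\[
\vartheta(\bk)+\vartheta(-\bk)=2\pi\nu
\]
for an integer $\nu$. Its parity $\nu(\bk_*)\in\Z_2$ is the \emph{charge} of $e$ at $\bk_*$.
\end{definition}

The charge is additive under products of gauges, and it vanishes if $U$ is continuous at $\bk_*$. In particular it does not depend on $f$.

A basis of $\Lambda^*$ determines six coordinate $2$-tori $\Pi\subset\T^3$ that are invariant under $\bk\mapsto-\bk$. Each contains four points of $\mathcal K$ and has a Fu--Kane--Mele invariant. We use it in the form \cite{FuKane}, \cite[Eq.~(1.1)]{MT}
\begin{equation}\label{eq:FKM}
\FKM(\Pi)=\frac1{2\pi}\left(\oint_{\T_\pi}\A-\oint_{\T_0}\A-\int_{\EBZ}\F\right)\bmod 2 .
\end{equation}
Here $\EBZ$ is the half of $\Pi$ bounded by two invariant circles $\T_0$ and $\T_\pi$. The Berry connection $\A=-\iu\sum_a\scal{e_a}{\di e_a}$ is computed in any continuous, piecewise smooth symmetric frame on these circles, and $\F$ is the Berry curvature. The \emph{strong index} is the sum of the invariants of two parallel tori \cite{FKM}.

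\subsection{Main results}

Everything rests on the following estimate.

\begin{theorem}\label{thm:main}
Give $S^2$ any Riemannian metric, and let $\mu_1$ be the first positive eigenvalue of its Laplacian. For every non-constant harmonic map $g\colon S^2\to G$ there is a smooth non-zero $X\colon S^2\to\g$ with
\[
H_g(X)=-E[g]\le-\mu_1\|X\|^2 .
\]
On the round unit sphere, the lowest eigenvalue of the Jacobi operator of $g$ is therefore at most $-2$. This bound is sharp.
\end{theorem}

\begin{theorem}\label{thm:regularity}
Let $G$ be any compact connected Lie group with a bi-invariant metric. Let $u\colon M\to G$ be either locally minimizing for a functional \eqref{eq:Etilde}, or a stable stationary harmonic map. Then the singular set of $u$ is empty if $n\le3$, is discrete if $n=4$, and has Hausdorff dimension at most $n-4$ if $n\ge5$.
\end{theorem}

The bound cannot be improved for any non-abelian $G$. Indeed $\pi_3(G)\ne0$, so a minimizer on the $4$-ball with homotopically non-trivial smooth boundary values must have a singular point. That point is interior by \cite{SU83}.

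Schoen and Uhlenbeck included the lower order terms in \cite{SU82} with global Coulomb gauges in view. In dimension three their existence now follows for every structure group.

\begin{corollary}\label{cor:coulomb}
Let $A$ and $A_0$ be smooth connections on a principal $G$-bundle over a closed Riemannian $3$-manifold. Then $\|u^*A-A_0\|^2$ attains its minimum over the $H^1$ gauge transformations $u$. Every minimizer is smooth and satisfies $\di_{A_0}^*(u^*A-A_0)=0$.
\end{corollary}

The next statement removes the restriction $m\le3$ from the theorem of Panati and Pisante. It involves only $G=U(m)$, so it can also be obtained by combining \cite{PP} with \cite{Krantz}. We include it because its proof is the first step towards Theorem~\ref{thm:TRS}.

\begin{theorem}\label{thm:wannier}
Suppose that the Chern numbers of $P$ vanish, and let $m$ be arbitrary. Then $\Omega$ attains its minimum. Every minimizer is real-analytic on $\T^3$, and its Wannier functions satisfy $\|w_a(\gamma)\|\le C\eu^{-\beta|\gamma|}$ for some $C,\beta>0$.
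\end{theorem}

In the last theorem, $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices. A \emph{blow-up} of $e=fU$ at $\bk_*$ is a limit of the maps $x\mapsto U(\rho x)$ along a sequence $\rho\to0$.

\begin{theorem}\label{thm:TRS}
Suppose that $P$ is time-reversal symmetric, with arbitrary Fu--Kane--Mele invariants. Then $\Omega$ attains a finite minimum among symmetric frames. Every such minimizer $e$ has the following properties.
\begin{enumerate}
\item\label{it:analytic} It is real-analytic on $\T^3\setminus\mathcal K$.
\item\label{it:decay} Its Wannier functions satisfy $\|w_a(\gamma)\|\le C(1+|\gamma|)^{-3}$.
\item\label{it:charge} For each invariant torus, $\FKM(\Pi)=\sum_{\bk_*\in\Pi\cap\mathcal K}\nu(\bk_*)\bmod2$.
\item\label{it:two} If $m=2$, then $e$ is analytic at every point of charge $0$. At a point of charge $1$, every blow-up has the form
\[
x\longmapsto g_0\,\frac{\sigma\cdot Ox}{|x|},\qquad g_0\in SU(2),\quad O\in O(3).
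\]
In particular, the strong index is the parity of the number of singular points of $e$.
\end{enumerate}
\end{theorem}

If some $\FKM(\Pi)$ is non-zero, no continuous symmetric frame exists \cite{FMP}. No symmetric frame then has summable Wannier functions, so the exponent in \eqref{it:decay} is optimal.

\section{The gradient of the Wess--Zumino action}\label{sec:gradient}

\subsection{Energy of a product}

For two maps $u,h\colon M\to G$ one has $(uh)^{-1}\di(uh)=\Ad_{h^{-1}}(\alpha+\di h\,h^{-1})$. This gives the metric part of the Polyakov--Wiegmann formula \cite{PW},
\[
E[uh]=E[u]+E[h]+2\int_M\scal{\alpha}{\di h\,h^{-1}} .
\]
For $h=\eu^{tZ}$ we have $\di h\,h^{-1}=t\,\di Z+\frac{t^2}2[Z,\di Z]+O(t^3)$. Hence $u$ is harmonic exactly when $\di^*\alpha=0$, and
\begin{equation}\label{eq:hessian}
H_u(Z)=\int_M\Big(|\di Z|^2+\scal{\alpha}{[Z,\di Z]}\Big).
\end{equation}

\subsection{Derivative of the Wess--Zumino action}

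Let $g\colon S^2\to G$ be smooth. For a $1$-form $\alpha$ and a function $Z$, we write $\alpha_1,\alpha_2$ and $Z_1,Z_2$ for the components of $\alpha$ and $\di Z$ in a local oriented orthonormal frame. The derivative of the action is computed in \cite[Sec.~3.1]{MT}. In our normalization it reads
\begin{equation}\label{eq:dWZ}
\delta\WZ(Z):=\frac{\di}{\di t}\Big|_{t=0}\WZ[g\,\eu^{tZ}]=\int_{S^2}\scal{Z}{[\alpha_1,\alpha_2]} .
\end{equation}
To see this, extend $g\,\eu^{tZ}$ by attaching the collar $(s,x)\mapsto g\,\eu^{sZ}$, $0\le s\le t$, to an extension of $g$.

\begin{proposition}\label{prop:gradient}
Let $g$ be harmonic. There is a unique smooth $X\colon S^2\to\g$ of mean zero such that
\begin{equation}\label{eq:X}
X_1=\alpha_2,\qquad X_2=-\alpha_1 .
\end{equation}
It is the $H^1$-gradient of the Wess--Zumino action:
\begin{equation}\label{eq:gradient}
\delta\WZ(Z)=\int_{S^2}\scal{\di X}{\di Z}\qquad\text{for all }Z .
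\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{eq:X} says that $\di X=-*\alpha$. The right-hand side is closed because $\di^*\alpha=0$, and it is exact because $S^2$ is simply connected.

By the Maurer--Cartan equation, $\di\alpha$ equals $-[\alpha_1,\alpha_2]$ times the area form. Stokes' theorem then turns \eqref{eq:dWZ} into
\[
\delta\WZ(Z)=-\int_{S^2}\scal{Z}{\di\alpha}=\int_{S^2}\Big(\scal{Z_1}{\alpha_2}-\scal{Z_2}{\alpha_1}\Big).
\]
By \eqref{eq:X} this is \eqref{eq:gradient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $X$ from Proposition~\ref{prop:gradient}. By \eqref{eq:X} we have $|\di X|=|\alpha|$, so $\|\di X\|^2=E[g]>0$. The antisymmetry of $\chi$ and \eqref{eq:X} give
\[
\scal{\alpha}{[X,\di X]}=\scal{X}{[X_1,\alpha_1]+[X_2,\alpha_2]}=-2\scal{X}{[\alpha_1,\alpha_2]} .
\]
The cross term in \eqref{eq:hessian} is thus $-2\,\delta\WZ(X)$, which equals $-2\|\di X\|^2$ by \eqref{eq:gradient}. Hence
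\[
H_g(X)=-\|\di X\|^2=-E[g].
\]
Since $X$ has mean zero, $\|\di X\|^2\ge\mu_1\|X\|^2$. On the round unit sphere $\mu_1=2$.

For sharpness, complete the square in \eqref{eq:hessian}:
\[
H_g(Z)=\int_{S^2}\Big(\big|\di Z+\tfrac12[\alpha,Z]\big|^2-\tfrac14\big|[\alpha,Z]\big|^2\Big).
\]
For the equator $g(x)=\iu\,\sigma\cdot x$ of $SU(2)$, the matrices $\alpha_1,\alpha_2$ have operator norm $1$. So $|[\alpha_j,Z]|\le2|Z|$, and $H_g(Z)\ge-2\|Z\|^2$ for all $Z$.
\end{proof}

\begin{remark}[Fields of the form $U_P$]\label{rk:UP}
Let $g=\sigma\cdot F$, where $F\colon S^2\to S^2$ is holomorphic or antiholomorphic of degree $d$. Then $\alpha=\iu\,\sigma\cdot(F\times\di F)$. As $F$ is weakly conformal, \eqref{eq:X} gives
\begin{equation}\label{eq:example}
X=\mp\,\iu\,\sigma\cdot(F-\overline F),\qquad\|X\|^2\le8\pi,\qquad E[g]=16\pi|d|,
\end{equation}
where $\overline F$ is the mean of $F$. For $F(x)=x$ we have $g=U_P$ with $P=\frac12(\Id-\sigma\cdot x)$, and $g\,\eu^{tX}=\eu^{-\iu t}\eu^{\iu(\pi+2t)P}$. Up to a scalar phase, this is the extension of $U_P$ used in \cite{MT}.
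\end{remark}

\subsection{Cones and their equivariant version}

From now on $S^2$ is round. Let $g\colon S^2\to G$ be harmonic, and let $u(x)=g(x/|x|)$ be the cone over $g$ in $\R^3$. For $Y\colon S^2\to\g$ and $\zeta\in C_c^\infty(\R)$ put
\[
Z(x)=|x|^{-1/2}\,\zeta(\log|x|)\,Y(x/|x|).
\]
The form $u^{-1}\di u$ has no radial component, so \eqref{eq:hessian} becomes
\begin{equation}\label{eq:hardy}
H_u(Z)=\|Y\|^2\int_\R(\zeta')^2+\Big(H_g(Y)+\tfrac14\|Y\|^2\Big)\int_\R\zeta^2 .
\end{equation}
If $H_g(Y)<-\frac14\|Y\|^2$, this is negative for slowly varying $\zeta$. Taking $Y=X$, we obtain the following from Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:cone}
If $g\colon S^2\to G$ is harmonic and non-constant, then $H_u(Z)<0$ for some $Z\in C_c^\infty(\R^3\setminus\{0\};\g)$.
\end{proposition}

Under time-reversal symmetry only equivariant variations are allowed. The field $X$ is not one of them, because the antipodal map reverses orientation. It still gives a strong constraint.

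\begin{proposition}\label{prop:equivariant}
Let $g\colon S^2\to U(m)$ be harmonic and equivariant. Suppose that $H_u(Z)\ge0$ for all equivariant $Z$ with compact support in $\R^3\setminus\{0\}$. Then
\begin{equation}\label{eq:94}
E[g]\le\tfrac94\|X\|^2 .
\end{equation}
If $m=2$, then either $g$ is a constant in $SU(2)$, or $g(x)=g_0\,\sigma\cdot Ox$ with $g_0\in SU(2)$ and $O\in O(3)$. In the second case $\det g=-1$.
\end{proposition}

\begin{proof}
The pullback of $\alpha$ by the antipodal map is $\Theta\alpha$, and this pullback anticommutes with the Hodge star. Since $X$ has mean zero, it follows that $X(-x)=-\Theta X(x)$. The three fields $x_jX$ are therefore equivariant.

On $S^2$ we have $\sum_jx_j^2=1$, $\sum_jx_j\,\di x_j=0$ and $\sum_j|\di x_j|^2=2$. So \eqref{eq:hessian} and Theorem~\ref{thm:main} give
\[
\sum_jH_g(x_jX)=H_g(X)+2\|X\|^2=-E[g]+2\|X\|^2 .
\]
By \eqref{eq:hardy} and the hypothesis, the left-hand side is at least $-\frac14\|X\|^2$. This proves \eqref{eq:94}.

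Now let $m=2$. A constant equivariant map takes its value in $Sp(1)=SU(2)$, so assume that $g$ is non-constant. The map $\det g$ is harmonic from $S^2$ to the circle, hence constant. Up to a phase, $g$ is thus a harmonic sphere in $SU(2)=S^3$. Every such sphere is a holomorphic or antiholomorphic map onto an equator \cite{Almgren,Calabi}. Hence $g=g_0\,\sigma\cdot F$, with $g_0\in U(2)$ and with $F$ as in Remark~\ref{rk:UP}, of degree $d\neq0$.

From \eqref{eq:example} and \eqref{eq:94} we get $16\pi|d|\le18\pi$. So $F$ is a conformal diffeomorphism. Its conformal factor is even by equivariance, which forces $F$ to be an isometry $x\mapsto Ox$. Finally $\Theta\sigma_j=-\sigma_j$, so equivariance of $g$ amounts to $\Theta g_0=g_0$.
\end{proof}

\section{Proof of the regularity theorems}\label{sec:proofs}

\subsection{Harmonic maps and Coulomb gauges}

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
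A minimizing cone has non-negative Hessian, so Proposition~\ref{prop:cone} shows that every minimizing cone $\R^3\to G$ is constant. For locally minimizing maps the claim follows from Theorem~\ref{thm:SU}.

For stable stationary maps we verify the two hypotheses of Theorem~\ref{thm:Hsu}. The first holds by Theorem~\ref{thm:main}. For the second, let $v(x,z)=g(x/|x|)$ on $\R^3\times\R^{n-3}$, with $g$ non-constant. Take $Z$ from Proposition~\ref{prop:cone} and a non-zero $\eta\in C_c^\infty(\R^{n-3})$. By \eqref{eq:hessian},
\[
H_v\big(Z(x)\,\eta(z/L)\big)=L^{n-3}\Big(H_u(Z)\int\eta^2+O(L^{-2})\Big),
\]
which is negative for large $L$.\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:coulomb}]
In a local trivialization the integrand is $|u^{-1}\di u+\Ad_{u^{-1}}A-A_0|^2$, which has the form \eqref{eq:Etilde}. A minimizer exists by the direct method, and it is smooth by Theorem~\ref{thm:regularity}.

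Put $a=u^*A-A_0$. The first variation gives $\int\scal{a}{\di_{A_0}Z+[a,Z]}=0$ for all $Z$. Since $\scal a{[a,Z]}=0$, this says that $\di_{A_0}^*a=0$.
\end{proof}

\subsection{Maximally localized Wannier functions}

We first reduce the spread to a local functional, following \cite{PP}. Let $e$ minimize $\Omega$ in some class of frames, and let $r_a$ be its centres. Let $\Omega_r$ be the functional obtained by freezing the centres at these values. For every $e'$ in the class,
\[
\Omega_r[e]=\Omega[e]\le\Omega[e']\le\Omega_r[e'] .
\]
So $e$ also minimizes $\Omega_r$.

On a small ball write $e=fU$, with $f$ an analytic frame. Put
\[
A_j=f^*(\iu\partial_j+y_j)f,\qquad R_j=\diag(r_{1,j},\dots,r_{m,j}).
\]
The component of $(\iu\partial_j+y_j)(fU)$ orthogonal to $\Ran P$ is $\big((\Id-P)(\iu\partial_j+y_j)f\big)U$. Its Hilbert--Schmidt norm does not depend on $U$. Up to an additive constant and a positive factor, the contribution of the ball to $\Omega_r$ is therefore
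\begin{equation}\label{eq:local}
\int\sum_j\big|\iu\partial_jU+A_jU-UR_j\big|^2 .
\end{equation}
This has the form \eqref{eq:Etilde} with $G=U(m)$. With $B_j=U^*(\iu\partial_jU+A_jU)$, its Euler--Lagrange equation is $\sum_j(\iu\partial_jB_j+[R_j,B_j])=0$. This is a system
\begin{equation}\label{eq:EL}
\Delta U=N(\bk,U,\nabla U),\qquad|N|\le C(1+|\nabla U|^2),
\end{equation}
with $N$ real-analytic.

\begin{proof}[Proof of Theorem~\ref{thm:wannier}]
A smooth frame exists \cite{Panati}, so the infimum of $\Omega$ is finite. Multiplying $e_a$ by $\eu^{-\iu\bk\cdot\gamma}$, $\gamma\in\Lambda$, shifts its centre by $\gamma$ and leaves $\Omega$ unchanged. There is thus a minimizing sequence with bounded centres, and it is bounded in $H^1$. Locally it is described by $U(m)$-valued maps, so a subsequence converges weakly in $H^1$ and almost everywhere to a frame. By lower semicontinuity this frame is a minimizer.

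For any minimizer, $U$ locally minimizes \eqref{eq:local}, and so is smooth by Theorem~\ref{thm:regularity}. Smooth solutions of \eqref{eq:EL} are analytic \cite{Morrey}. Hence $e$ extends holomorphically to a complex neighbourhood of $\T^3$, and its Fourier coefficients decay exponentially.
\end{proof}

\subsection{Symmetric frames: existence and decay}

In the rest of this section $P$ is time-reversal symmetric.

\begin{lemma}\label{lem:existence}
There is a symmetric frame of class $H^1$.
\end{lemma}

\begin{proof}
The Chern numbers vanish by symmetry, so the determinant line of $\Ran P$ has a smooth unit section $s$. On this line $\theta^2=(-1)^m=1$. Hence $\theta s(\bk)=c(\bk)s(-\bk)$ with $c\colon\T^3\to U(1)$ even. An even map has no winding, so $c=\eu^{\iu\phi}$ with $\phi$ smooth and even. After replacing $s$ by $\eu^{\iu\phi/2}s$ we have $\theta s(\bk)=s(-\bk)$.

The orthonormal bases of $\Ran P(\bk)$ with $e_1\wedge\dots\wedge e_m=s(\bk)$ form a bundle with fibre $SU(m)$. The involution $e\mapsto(\theta e)J$ acts on it and covers $\bk\mapsto-\bk$. Remove small open balls around the points of $\mathcal K$. The involution is then free on the base, and the quotient is a bundle with $2$-connected fibre over a compact $3$-manifold. It has a smooth section, which is a symmetric frame $e$ outside the balls.

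On the boundary of each ball write $e=fU$, with $f$ as in \eqref{eq:localframe}, and extend $U$ to be constant along the radii. The extension is equivariant, and $|\nabla U|\le C/|\bk|$ is square integrable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TRS}, existence and part \eqref{it:analytic}]
The antiunitary map $v\mapsto\theta v(-\,\cdot)$ commutes with $\iu\partial_j+y_j$, and it takes $e_{2a-1}$ to $e_{2a}$. So the two members of a Kramers pair have the same centre, and the integrand of $\Omega_r$ is even in $\bk$ on symmetric frames. Shifting both members of a pair by the same lattice vector preserves the symmetry. By Lemma~\ref{lem:existence}, the direct method used above therefore gives a symmetric minimizer.

Let $B$ be a ball disjoint from $-B$. Any modification of a minimizer $e$ in $B$ can be copied symmetrically to $-B$, which doubles the change in $\Omega_r$. Hence $U$ minimizes \eqref{eq:local} in $B$ without any constraint, and it is analytic there as before.
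\end{proof}

Fix a symmetric minimizer $e=fU$ near a point of $\mathcal K$. Write $B_\rho$ for the ball of radius $\rho$ around this point, and put
\[
D(\rho):=\int_{B_\rho}|\nabla U|^2,\qquad U_\rho(x):=U(\rho x).
\]
Let $V$ be equivariant and equal to $U$ on $\partial B_\rho$. The zeroth order terms inside the square in \eqref{eq:local} are bounded, so minimality gives
\begin{equation}\label{eq:comparison}
D(\rho)^{1/2}\le\Big(\int_{B_\rho}|\nabla V|^2\Big)^{1/2}+C\rho^{3/2}.
\end{equation}

\begin{lemma}\label{lem:blowup}
Near the origin, $|\nabla^\ell U(\bk)|\le C_\ell|\bk|^{-\ell}$ for every $\ell$. Every sequence $\rho\to0$ has a subsequence along which $U_\rho$ converges in $C^\infty_{\mathrm{loc}}(\R^3\setminus\{0\})$ to a cone $g(x/|x|)$, where $g$ satisfies the hypotheses of Proposition~\ref{prop:equivariant}.
\end{lemma}

\begin{proof}
Let $Q(\rho)$ be the integral over $\partial B_\rho$ of the squared radial derivative of $U$. The competitor $V(\bk)=U(\rho\bk/|\bk|)$ has energy $\rho(D'-Q)$. Squaring \eqref{eq:comparison} gives
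\[
D\le(1+\rho)\rho\,(D'-Q)+C\rho^2,
\qquad\text{hence}\qquad
\frac{\di}{\di\rho}\,\frac{(1+\rho)D}{\rho}\ge\frac Q\rho-C .
\]
Integrating from $\rho$ to a fixed small $\rho_0$, we obtain
\begin{equation}\label{eq:monotone}
D(\rho)\le C\rho,\qquad\int_0^{\rho_0}\frac{Q(\rho)}\rho\,\di\rho<\infty .
\end{equation}

The maps $U_\rho$ thus have locally bounded energy. On each ball $B(x,|x|/2)$, for small $\rho$, they minimize without constraint the functional \eqref{eq:local} with coefficients $\rho A_j(\rho\,\cdot)$ and $\rho R_j$. These coefficients tend to zero. By Theorem~\ref{thm:compactness}, a subsequence converges to a map $u$ that is locally energy minimizing in $\R^3\setminus\{0\}$. This limit is smooth by Theorem~\ref{thm:regularity}, so the convergence is in $C^\infty_{\mathrm{loc}}$. Since this holds for every sequence, all derivatives of $U_\rho$ on the unit sphere stay bounded as $\rho\to0$. This is the first claim.

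The second estimate in \eqref{eq:monotone} shows that $u$ has zero radial derivative. So $u$ is a cone, and it is harmonic and equivariant. If $Z$ is equivariant and compactly supported away from the origin, then $U_\rho\,\eu^{tZ}$ is an admissible competitor for the rescaled functional. The second derivative of that functional at $t=0$ is non-negative and converges to $2H_u(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TRS}, part \eqref{it:decay}]
Let $\delta(\bk)=\dist(\bk,\mathcal K)$. By part \eqref{it:analytic} and Lemma~\ref{lem:blowup}, $\|\nabla^\ell e\|\le C_\ell\,\delta^{-\ell}$.

For large $|\gamma|$, choose a smooth cutoff $\eta$ that equals $1$ on $\{\delta\le1/|\gamma|\}$, vanishes on $\{\delta\ge2/|\gamma|\}$, and satisfies $|\nabla^\ell\eta|\le C_\ell|\gamma|^\ell$. The contribution of $\eta e_a$ to $w_a(\gamma)$ is $O(|\gamma|^{-3})$, by the volume of the support. Four integrations by parts bound the contribution of $(1-\eta)e_a$ by
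\[
C|\gamma|^{-4}\int_{\delta\ge1/|\gamma|}\delta^{-4}\,\di\bk\le C|\gamma|^{-3}. \qedhere
\]
\end{proof}

\subsection{Symmetric frames: charges and singularities}

\begin{proof}[Proof of Theorem~\ref{thm:TRS}, part \eqref{it:charge}]
The four points of $\Pi\cap\mathcal K$ lie on the boundary of $\EBZ$. Remove a small half-disc around each of them. On its diameter $[-p,p]$, choose a smooth equivariant map $U'$ with $U'(0)=\Id$ and $U'(\pm p)=U(\pm p)$.

Evaluate \eqref{eq:FKM} in the symmetric frame that equals $fU'$ on the diameters and $e$ elsewhere on $\T_0\cup\T_\pi$. Apply Stokes' theorem with the frame $f$ on the half-discs, and with the frame $e$ on the rest of $\EBZ$. Modulo $2$, what remains is the sum of four winding numbers. Each is the winding number of the determinant around the boundary of a half-disc, taken with $U$ on the arc and $U'$ on the diameter.

Write $\det U=\eu^{\iu\vartheta}$ and $\det U'=\eu^{\iu\vartheta'}$, with $\vartheta'$ odd. The winding number is, up to sign,
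\[
\frac{\vartheta(p)-\vartheta(-p)}{2\pi}-\frac{\vartheta'(p)-\vartheta'(-p)}{2\pi}
=2\,\frac{\vartheta(p)-\vartheta'(p)}{2\pi}-\nu .
\]
Since $U(p)=U'(p)$, this is congruent to $\nu$ modulo $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TRS}, part \eqref{it:two}]
The charge is preserved under uniform convergence on the unit sphere, so every blow-up has the same charge as $U$. By Lemma~\ref{lem:blowup} and Proposition~\ref{prop:equivariant}, a blow-up is of one of two kinds. It is either a constant in $SU(2)$, of charge $0$, or a map $g_0\,\sigma\cdot Ox/|x|$, of determinant $-1$ and hence of charge $1$. This proves the statement about points of charge $1$.

Suppose now that the charge is $0$, so that all blow-ups are constant. On $\partial B_\rho$ we can then write $U=c_\rho\,\eu^{Z}$, with $c_\rho\in SU(2)$ and with $Z$ equivariant and uniformly $o(1)$ as $\rho\to0$. The harmonic extension $\widetilde Z$ of $Z$ to $B_\rho$ is also equivariant and $o(1)$. An expansion in spherical harmonics shows that
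\[
\int_{B_\rho}|\nabla\widetilde Z|^2\le\frac\rho2\int_{\partial B_\rho}|\nabla_{\mathrm{tan}}Z|^2 .
\]
So $V=c_\rho\,\eu^{\widetilde Z}$ has energy at most $(\frac12+o(1))\rho D'(\rho)$. For small $\rho$, \eqref{eq:comparison} gives
\[
D\le\tfrac23\rho D'+C\rho^3,\qquad\text{hence}\qquad\big(\rho^{-3/2}D\big)'\ge-C\rho^{1/2}.
\]
It follows that $D(\rho)\le C\rho^{3/2}$.

Consider the annulus $\frac12<|x|<2$. By \eqref{eq:EL} and the gradient bound of Lemma~\ref{lem:blowup}, we have $|\Delta U_\rho|\le C(|\nabla U_\rho|+\rho^2)$ there. Linear interior estimates yield
\[
\sup_{|x|=1}|\nabla U_\rho|\le C\big(\rho^{-1}D(2\rho)\big)^{1/2}+C\rho^2\le C\rho^{1/4}.
\]
Thus $|\nabla U|\le C|\bk|^{-3/4}$, and $\nabla U\in L^q$ for some $q\in(3,4)$.

A point has zero capacity, so \eqref{eq:EL} holds weakly across the origin. Since $q>3$, the usual $L^q$ and Schauder bootstrap shows that $U$ is smooth there, and therefore analytic. The singular points of $e$ are thus exactly the points of charge $1$. The last assertion follows by applying part \eqref{it:charge} to two parallel tori.
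\end{proof}

\section{Conclusions and perspectives}\label{sec:conclusions}

The Wess--Zumino action does not appear in the energy, yet its gradient is a direction of steep enough descent at every harmonic sphere in a compact Lie group. This excludes all singularities of codimension three. Time reversal makes the gradient odd, and so forbids that direction at the invariant momenta. Singularities can survive there, and their charges add up to the Fu--Kane--Mele invariants.

Three questions are not answered here. First, Theorem~\ref{thm:regularity} shows that singular points are isolated in dimension four, but it does not describe their tangent maps. On $S^3$ the conserved current has a $1$-form as its potential, and the argument of Section~\ref{sec:gradient} does not close.

Second, for $m\ge4$ we have the constraint \eqref{eq:94}, but no classification of the equivariant cones. In particular, we do not know whether a symmetric minimizer can be singular at a point of charge $0$.

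Third, it is natural to ask whether Theorem~\ref{thm:regularity} extends to all compact symmetric spaces with $\pi_2=0$. The field $X$ does not help directly, since for a map into a symmetric subspace of $G$ it need not be tangent to that subspace, as Remark~\ref{rk:UP} shows.

\appendix

\section{Regularity criteria for harmonic maps}

We state the known results used in Section~\ref{sec:proofs}. Here $N$ is a compact Riemannian manifold without boundary, isometrically embedded in a Euclidean space, and $M$ has dimension $n$. A textbook account of the minimizing case is \cite{Simon}.

\begin{theorem}[Schoen--Uhlenbeck {\cite[Thm.~IV]{SU82}}]\label{thm:SU}
Suppose that every energy minimizing map $\R^3\to N$ of the form $g(x/|x|)$, with $g$ smooth, is constant. Let $u\colon M\to N$ be locally minimizing for a functional \eqref{eq:Etilde}. Then the singular set of $u$ is empty if $n\le3$, discrete if $n=4$, and of Hausdorff dimension at most $n-4$ if $n\ge5$.
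\end{theorem}

\begin{theorem}[Compactness \cite{SU82,Luckhaus}]\label{thm:compactness}
Let $u_j$ be maps of bounded energy from a Euclidean ball into $N$. Suppose that they minimize functionals \eqref{eq:Etilde} whose coefficients $b_j,c_j$ tend to zero in $C^\infty$. Then a subsequence converges in $H^1_{\mathrm{loc}}$ to a locally energy minimizing map. The convergence is in $C^\infty_{\mathrm{loc}}$ away from the singular set of the limit.
\end{theorem}

\begin{theorem}[Stable stationary maps \cite{HongWang,Hsu}]\label{thm:Hsu}
Suppose that
\begin{enumerate}
\item there is no non-constant stable harmonic map $S^2\to N$;
\item no map $v(x,z)=g(x/|x|)$ on $\R^3\times\R^{n-3}$, with $g\colon S^2\to N$ smooth, harmonic and non-constant, is stable.
\end{enumerate}
Then the conclusion of Theorem~\ref{thm:SU} holds for every stable stationary harmonic map $M\to N$.
\end{theorem}

We recall how the two hypotheses of Theorem~\ref{thm:Hsu} enter. By Lin's blow-up analysis \cite{Lin}, a loss of energy along a sequence of stable stationary maps produces a non-constant harmonic sphere, and this sphere inherits stability. The first hypothesis thus gives strong $H^1_{\mathrm{loc}}$ compactness, which is Hsu's theorem \cite{Hsu}. Together with the small energy theorem \cite{Bethuel}, this allows the Federer dimension reduction as in \cite[Ch.~3]{Simon}. If the conclusion failed, iterated tangent maps would end in a stable map of the kind excluded by the second hypothesis. These arguments are local and all blow-up limits are Euclidean, so they apply to any smooth metric on $M$.

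\end{document}
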